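\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\Lin}{\mathscr{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[2][]{\left\|#2\right\|_{#1}}
\newcommand{\jap}[1]{\langle #1\rangle}

\title{\textbf{\Large Existence, uniqueness and global attraction of the normal solution for hard spheres in uniform shear flow}}
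\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Boltzmann equation for hard spheres in uniform shear flow, with no restriction on the shear rate or on the distance to equilibrium. We prove that, up to symmetries, there is exactly one eternal solution besides the Dirac mass. It leaves the Dirac mass at $t=-\infty$ along the principal eigenfunction of a linear branching equation, and it becomes Maxwellian as $t\to\infty$. Its orbit attracts all solutions, uniformly in the initial data. Every nontrivial solution approaches one of its time translates at the rate $e^{-ct^2}$, and solutions started at vanishing temperature converge to it at every Knudsen number. This establishes the normal solution, or hydrodynamic attractor, of this flow for the full nonlinear collision operator. Its reduced viscosity decays like the inverse of the reduced shear rate, whereas the BGK model predicts the power $-4/3$.

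\medskip\noindent\textbf{Keywords.} Boltzmann equation, Homoenergetic solutions, Hard spheres, Eternal solutions, Hydrodynamic attractor

\medskip\noindent\textbf{Mathematical Subject Classification:} 35Q20, 82C40, 35B41, 35B53
\end{abstract}

\tableofcontents

\section{Introduction}
A dilute gas of hard spheres is described by the Boltzmann equation
\begin{align}\label{eq:BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad x,v\in\R^3 .
\end{align}
Velocity distributions with atoms will be essential, so we define the collision operator on measures. The gain term is given by
\begin{align*}
\int\varphi\,dQ^+(f,g)=\frac1{4\pi}\iiint_{\R^3\times\R^3\times S^2}|v-v_*|\,\varphi(v')\,d\sigma\,f(dv)\,g(dv_*),\qquad v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma ,
\end{align*}
and we set
\begin{align*}
\nu_f(v)=\int|v-v_*|\,f(dv_*),\qquad Q(f,g)=Q^+(f,g)-\tfrac12(\nu_f\,g+\nu_g\,f).
\end{align*}
Both $Q^+$ and $Q$ are symmetric and bilinear, and $Q$ conserves mass, momentum and energy.

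\subsection{Homoenergetic solutions}
Uniform shear flow is the homoenergetic solution $F(t,x,v)=g(t,v-Kx_2e_1)$ of \eqref{eq:BE}, where $K$ is the shear rate. The function $g$ solves
\begin{align}\label{eq:K}
\partial_tg=K\,\D g+Q(g,g),\qquad \D:=v_2\,\partial_{v_1}.
\end{align}
Let $K>0$ and let $\varrho$ be the mass of $g$. If time is measured in units of $1/K$ and velocity in units of $K/\varrho$, we obtain the equation
\begin{align}\label{eq:main}
\partial_tf=\D f+Q(f,f)
\end{align}
for a probability measure $f_t$. The mean $V_t$ of $f_t$ satisfies $V_t'=-(V_t)_2\,e_1$, and $f_t(\cdot+V_t)$ is again a solution. We may therefore assume that $f$ is \emph{centered}, that is $V_t=0$. The temperature $T$ and the shear stress $P_{12}$ are
\begin{align*}
T(f)=\frac13\int|v|^2f(dv),\qquad P_{12}(f)=\int v_1v_2\,f(dv).
\end{align*}
No parameter is left in \eqref{eq:main}. The ratio of shear rate to collision frequency, called the reduced shear rate or Knudsen number, is $\eps=T^{-1/2}$.

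These flows go back to Galkin and Truesdell, see \cite{TM}. Cercignani \cite{Cer} proved existence of solutions. For Maxwell molecules the reduced shear rate is constant in time, and self-similar profiles for small shear were studied in \cite{JNV1,BNV,DL1}. For hard potentials, James, Nota and Vel\'azquez \cite{JNV2} found by a formal expansion that the gas heats up and becomes Maxwellian. This was proved by Kepka \cite{Kep} for initial data close to a Maxwellian of high temperature, and by Duan and Liu \cite{DL2} for small shear and well-prepared data. These two papers are the closest to ours. Both concern the range $\eps\ll1$ and give expansions of finite order with algebraic remainders. Formal results on other regimes of strong shear can be found in \cite{NV}.

\subsection{Normal solutions and linearization at the Dirac mass}
\paragraph{Normal solutions.}
The rheology of sheared gases rests on a stronger hypothesis than convergence to a Maxwellian, see \cite{GS}. One expects that the gas forgets its initial state and then follows one particular solution, the \emph{normal solution}, even when $\eps$ is not small. The non-Newtonian viscosity is by definition that of this solution. The Chapman--Enskog series is not a suitable way to define it, since already for the BGK model of hard spheres that series diverges \cite{SBD}.

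The hypothesis is supported by the BGK model \cite{SBD} and by simulations of hard spheres \cite{GBS}. The same idea appears in the physics of heavy ion collisions under the name \emph{hydrodynamic attractor} \cite{HS,JS}. For a BGK-type equation, hydrodynamic manifolds near equilibrium were recently constructed in \cite{Kog}. We know of no earlier proof that a normal solution of \eqref{eq:main} exists or is unique.

A solution that has forgotten its initial state should be defined for all $t\in\R$. We therefore classify such \emph{eternal} solutions. Without shear they are Maxwellians or Dirac masses, by a theorem of Lu and Mouhot \cite{LM}.

\paragraph{Linearization at the Dirac mass.}
The measure $\delta_0$ is a stationary solution of \eqref{eq:main}. If $f=m\delta_0+h$ with $h$ of small mass, then to first order
\begin{align}\label{eq:lin0}
\partial_th=\D h-|v|h+Jh,\qquad Jh:=2Q^+(\delta_0,h).
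\end{align}
We will show that this equation has a simple dominant eigenvalue $\lambda>0$ and that this eigenvalue selects the normal solution.

\paragraph{Physical interpretation.}
Equation \eqref{eq:lin0} describes a chain reaction. A moving particle is accelerated by the shear until it hits a particle at rest, and afterwards both of them move. At low temperature the energy is thus carried by a small fraction of particles whose speed is of order one. A model in which all particles collide at a rate fixed by the temperature cannot reproduce this mechanism.

\subsection{Main results}
\paragraph{Notation.}
For a signed measure $d$ we write $\norm[k]{d}=\int\jap v^k|d|(dv)$, where $\jap v=\sqrt{1+|v|^2}$. We let $d^\theta$ be the image of $d$ under $v\mapsto v/\sqrt\theta$ and put $\norm[k,\theta]{d}=\|d^\theta\|_k$. The functionals $T$ and $P_{12}$ are also applied to signed measures. Along a solution we write $M_k(t)=\int|v|^kf_t(dv)$, and $T(t)$ or $T_f(t)$ for $T(f_t)$. The quadratic Wasserstein distance is $W_2$.

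The centered Maxwellian with unit mass and temperature $\theta$ is $\mu_\theta$, and $\mu=\mu_1$. The linearized collision operator and the Navier--Stokes viscosity coefficient are
\begin{align*}
\Lin=-2Q(\mu,\cdot),\qquad \eta_0=\int v_1v_2\,\Lin^{-1}[v_1v_2\,\mu]\,dv>0 .
\end{align*}

\begin{defi}
A \emph{solution} of \eqref{eq:K} on an interval is a weakly continuous family of probability measures which satisfies \eqref{eq:K} in the sense of distributions and whose moments of all orders are locally bounded in time. It is \emph{eternal} if the interval is $\R$. Unless a shear rate is specified, we mean \eqref{eq:main}.
\end{defi}

\paragraph{Results.}
\begin{thm}\label{thm:unique}
There is a centered eternal solution $G\neq\delta_0$ such that every centered eternal solution is either $\delta_0$ or a time translate of $G$.
\end{thm}

We call $G$ the normal solution. It passes through every Knudsen number, and its two ends are described as follows.

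\begin{thm}\label{thm:structure}
With a suitable choice of the origin of time, $G$ has the following properties.
\begin{enumerate}
\item[(i)] We have $G_t=m_t\delta_0+h_t(v)\,dv$ with $h_t\in L^1$ and $m_t=\exp\big(-\int_{-\infty}^tM_1(s)\,ds\big)>0$.
\item[(ii)] There are $\lambda>0$ and a probability density $\Phi>0$ with $\lambda\Phi=\D\Phi-|v|\Phi+J\Phi$ such that, as $t\to-\infty$,
\begin{align*}
\|h_t-e^{\lambda t}\Phi\|_4=\mathcal O(e^{3\lambda t/2}),\qquad -\frac{P_{12}(G_t)}{T_G(t)}\to\frac{3\lambda}2 .
\end{align*}
\item[(iii)] As $t\to+\infty$,
\begin{align*}
\frac{\sqrt{T_G(t)}}t\to\frac{\eta_0}3,\qquad \|G_t-\mu_{T_G(t)}\|_{4,T_G(t)}=\mathcal O(1/t),\qquad-\frac{P_{12}(G_t)}{\sqrt{T_G(t)}}\to\eta_0 .
\end{align*}
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:attract}
In this statement all solutions are centered and defined on $[0,\infty)$.
\begin{enumerate}
\item[(i)] The orbit of $G$ attracts uniformly:
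\begin{align*}
\lim_{t\to\infty}\ \sup_f\ \inf_{s\in\R}W_2(f_t,G_s)=0 ,
\end{align*}
where the supremum is taken over all solutions.
\item[(ii)] Let $f^n$ be solutions with $0<T(f^n_0)\to0$. Then there are $t_n\to\infty$ such that $f^n_{t_n+t}\to G_t$ weakly and with all moments, locally uniformly in $t\in\R$.
\item[(iii)] There is a universal constant $c>0$ such that for every solution $f\ne\delta_0$ there are $C_f>0$ and a unique $s\in\R$ with
\begin{align*}
\norm[4]{f_t-G_{t+s}}\le C_f\,e^{-ct^2}\qquad\text{for all }t\ge0 .
\end{align*}
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item[(i)] Theorem \ref{thm:attract} (ii) is the loss of memory far from equilibrium. The data $f^n_0$ may have any shape, and the limit is the same at every finite value of $\eps$.
\item[(ii)] The rate in Theorem \ref{thm:attract} (iii) has the form $e^{-c/\eps^2}$, so it lies beyond all orders of the Hilbert expansion. The power $t^2$ is optimal. Indeed, if $f_0(\{0\})=0$, then $f_t(\{0\})=0$ for all $t$. Hence $\norm[0]{f_t-G_{t+s}}\ge m_{t+s}\ge e^{-Ct^2}$ for large $t$.
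\item[(iii)] The viscosity of $G$ divided by its Navier--Stokes value is $\eta^*=-P_{12}/(\eta_0\sqrt T)$. By Theorem \ref{thm:structure},
\begin{align*}
\eta^*\to1\quad(\eps\to0),\qquad\eta^*\sim\frac{3\lambda}{2\eta_0}\,\eps^{-1}\quad(\eps\to\infty).
\end{align*}
The BGK model gives $\eta^*$ of order $\eps^{-4/3}$ as $\eps\to\infty$, see \cite{GS}.
\item[(iv)] The temperature of $G$ is strictly increasing where it is small and where it is large. We do not prove that it is monotone in between, so in that range the constitutive law is obtained as a curve parametrized by time. Several constants come from compactness arguments and are not explicit. The proofs use identities that are specific to hard spheres.
\end{enumerate}
\end{rem}

Section \ref{sec:wp} collects the basic theory of measure solutions. Section \ref{sec:hot} treats high temperatures and shows that two solutions with the same temperature are exponentially close. Section \ref{sec:cold} contains the main new argument: a solution that has been cold since $t=-\infty$ has an atom of almost full mass, and it is determined by one number. The theorems are proved in Section \ref{sec:end}.

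\section{Well-posedness and regularity for measure solutions}\label{sec:wp}
In this section the shear rate is $K\in[0,1]$, and constants do not depend on it. The characteristics of $\D$ are
\begin{align*}
\Sigma_tv=(v_1-tv_2,v_2,v_3),\qquad\det\Sigma_t=1,\qquad\norm{\Sigma_t}\le1+|t| .
\end{align*}
For a measure $g\ge0$ and $\omega\in S^2$, let $g_\omega$ be the image of $g$ under $v\mapsto\omega\cdot v$. Define
\begin{align*}
\Ra(g)=\sup_{\omega\in S^2}\norm[L^\infty(\R)]{g_\omega},\qquad\U(g)=\sup_{w\in\R^3}\int\frac{g(dv)}{|v-w|},
\end{align*}
with $\Ra(g)=\infty$ if some $g_\omega$ has no bounded density. Transport by $\Sigma_t$ increases $\Ra$ and $\U$ by at most the factor $1+|t|$.

Parts (i) and (ii) of the next lemma go back to Carleman \cite{Car}, and (iii) to Bobylev \cite{Bob}.

\begin{lem}\label{lem:Q}
Let $f,g\ge0$ be finite measures with finite first moments.
\begin{enumerate}
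\item[(i)] The marginal $Q^+(\delta_v,\delta_{v_*})_\omega$ is Lebesgue measure on the interval of length $|v-v_*|$ centered at $\omega\cdot(v+v_*)/2$. Moreover,
\begin{align*}
\Ra(Q^+(f,g))\le\norm[0]f\norm[0]g,\qquad\U(Q^+(f,g))\le2\norm[0]f\norm[0]g .
\end{align*}
In particular $Q^+(f,g)$ has no atoms.
\item[(ii)] If $\Ra(g)<\infty$, then $Q^+(\delta_w,g)$ has the density
\begin{align}\label{eq:Carleman}
\frac{g_\omega(\omega\cdot v)}{\pi|v-w|},\qquad\omega=\frac{v-w}{|v-w|}.
\end{align}
Hence $Q^+(f,g)$ has a density, which is bounded by $\U(f)\Ra(g)/\pi$.
\item[(iii)] For $k\ge2$ we have $\frac1{2\pi}\int_{S^2}|v'|^kd\sigma\le\frac4{k+2}(|v|^2+|v_*|^2)^{k/2}$, with equality if $v_*=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The measure $Q^+(\delta_v,\delta_{v_*})$ is $|v-v_*|$ times the uniform probability on the sphere with diameter $[v,v_*]$. Part (i) follows from Archimedes' theorem on its projections and Newton's theorem on its potential.

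For (ii) we may take $w=0$. A uniform point on the sphere with diameter $[0,x]$ can be written as $(x\cdot\omega)\omega$, where $\omega$ has the law $(x\cdot\omega)_+d\omega/(\pi|x|)$. Thus
\begin{align*}
\int\varphi\,dQ^+(\delta_0,g)=\frac1\pi\int_{S^2}\int_0^\infty s\,\varphi(s\omega)\,g_\omega(s)\,ds\,d\omega ,
\end{align*}
which is \eqref{eq:Carleman} in polar coordinates.

Finally, $|v'|^2=\frac12(|v|^2+|v_*|^2)(1+\beta s)$ with $s$ uniform on $[-1,1]$ and $\beta\in[0,1]$, and $\beta=1$ if $v_*=0$. By convexity the average of $|v'|^k$ is largest for $\beta=1$. This gives (iii).
\end{proof}

Let $b_t$ be a weakly continuous family of probability measures with locally bounded moments. We denote by $\Tr^b_{s,t}$ the propagator of $K\D-\nu_{b_t}$. It multiplies a measure by $\exp(-\int_s^t\nu_{b_r}(\Sigma_{K(r-s)}v)\,dr)$ and then transports it by $\Sigma_{K(t-s)}$. Every solution satisfies
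\begin{align}\label{eq:Duhamel}
f_t=\Tr^f_{s,t}f_s+\int_s^t\Tr^f_{r,t}Q^+(f_r,f_r)\,dr .
\end{align}
We will also use the linear equation
\begin{align}\label{eq:diff}
\partial_td=K\D d+2Q(b,d)+q=K\D d-\nu_b\,d+\K_bd+q,\qquad\K_bd:=2Q^+(b,d)-\nu_d\,b .
\end{align}
The difference of two solutions $f,\bar f$ satisfies it with $b=(f+\bar f)/2$ and $q=0$. Duhamel's formula gives
\begin{align*}
|d_t|\le\Tr^b_{s,t}|d_s|+\int_s^t\Tr^b_{r,t}|\K_bd_r+q_r|\,dr .
\end{align*}
Suppose that $\norm[k+1]{d}$ is locally bounded. We test the transport equation solved by the right-hand side with $e^{-kKt/2}\jap v^k$ and obtain, in integrated form,
\begin{align}\label{eq:Kato}
\frac d{dt}\norm[k]d\le\frac{kK}2\norm[k]d-\int\nu_b\jap v^k|d|(dv)+\norm[k]{\K_bd}+\norm[k]q .
\end{align}

\begin{pro}\label{pro:wp}
\begin{enumerate}
\item[(i)] Every probability measure with finite moments of all orders is the initial value of a unique solution on $[0,\infty)$. Any two solutions satisfy
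\begin{align}\label{eq:stab}
\norm[2]{f_t-\bar f_t}\le\exp\Big(\int_s^t\big(1+\norm[3]{f_r+\bar f_r}\big)dr\Big)\norm[2]{f_s-\bar f_s},\qquad s\le t .
\end{align}
\item[(ii)] We have $T'=-\frac23KP_{12}$, and hence $|T'|\le KT$. If $f$ is a centered solution on $[t-1,t]$ and $T(t)\le\theta$, then $\norm[k]{f_t}\le C(k,\theta)$ for every $k$.
\item[(iii)] Let $f^n$ be centered solutions on $[-\tau_n,\infty)$ with shear rates $K_n\to K$. Assume that $\tau_n\to\infty$ and $\sup_nT(f^n_0)<\infty$. Then a subsequence converges to an eternal solution with shear rate $K$, weakly and with all moments, locally uniformly in time.
\end{enumerate}
\end{pro}
\begin{proof}
The identity for $T'$ follows by testing with $|v|^2$. For $k\ge3$, Lemma \ref{lem:Q} (iii) yields
\begin{align}\label{eq:mom}
M_k'\le\frac k2M_k+C_k(M_kM_1+M_{k-1}M_2)-\frac{k-2}{k+2}\int|v|^k\nu_f\,f(dv).
\end{align}
If $f$ is centered, then $\nu_f(v)\ge|v|$ by Jensen's inequality. On $[t-1,t]$ we therefore have $M_k'\le C(1+M_k)-cM_k^{1+1/k}$, which proves (ii).

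In (iii), the moments are bounded on compact time intervals by (ii), and $t\mapsto\int\varphi\,df^n_t$ is locally Lipschitz, uniformly in $n$, for each $\varphi\in C^1_c$. So a subsequence converges. We can pass to the limit in the equation because the collision term integrates a continuous function of linear growth against $f^n\otimes f^n$.

For existence, replace the kernel $|v-v_*|$ by $\min\{|v-v_*|,n\}$. The truncated equation is solved globally by a fixed point argument in \eqref{eq:Duhamel}. Its solutions satisfy \eqref{eq:mom} without the last term, so the compactness argument just given applies. Finally, energy conservation in collisions and $|v-v_*|\le\jap v\jap{v_*}$ give
\begin{align*}
\norm[2]{\K_bd}\le\int\nu_b\jap v^2|d|(dv)+2\norm[3]b\norm[2]d .
\end{align*}
Thus \eqref{eq:Kato} with $k=2$ implies \eqref{eq:stab}.
\end{proof}

From now on all solutions are continued to $t=+\infty$. Note that by (ii) a centered solution which equals $\delta_0$ at one time equals $\delta_0$ at all times.

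The next lemma adapts a known decomposition for the homogeneous equation \cite{Abr,MV,LM} to the presence of shear.

\begin{lem}\label{lem:dec}
Let $f$ be a centered solution with $\theta^{-1}\le T\le\theta$ on $[t-\tau-1,t]$. Then there is a function $\tilde f$ with
\begin{align*}
0\le\tilde f\le f_t,\qquad\|\tilde f\|_{L^\infty}\le C,\qquad\|f_t-\tilde f\|_0\le Ce^{-c\tau},
\end{align*}
where $c,C>0$ depend only on $\theta$.
\end{lem}
\begin{proof}
Put $s_0=t-\tau$. We have $\nu_f\ge\max\{|v|,M_1-|v|\}\ge M_1/2$ and $M_1\ge M_2^{3/2}M_4^{-1/2}$. Hence $\nu_f\ge c_0(\theta)>0$ on $[s_0,t]$. Define
\begin{align*}
g_s=\int_{s_0}^s\Tr^f_{r,s}Q^+(f_r,f_r)\,dr\le f_s,\qquad\tilde f=\int_{s_0}^t\Tr^f_{s,t}Q^+(g_s,g_s)\,ds\le f_t .
\end{align*}
By Lemma \ref{lem:Q} (i), $\Ra(g_s)+\U(g_s)\le3\int_0^\infty(1+r)e^{-c_0r}dr$. So $\tilde f$ is bounded by Lemma \ref{lem:Q} (ii). Moreover, $f_s-g_s=\Tr^f_{s_0,s}f_{s_0}$ satisfies $\norm[1]{f_s-g_s}\le C(1+s-s_0)e^{-c_0(s-s_0)}$. From
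\begin{align*}
f_t-\tilde f=\Tr^f_{s_0,t}f_{s_0}+\int_{s_0}^t\Tr^f_{s,t}Q^+(f_s+g_s,f_s-g_s)\,ds
\end{align*}
we get $\|f_t-\tilde f\|_0\le C(1+\tau)^2e^{-c_0\tau}$.
\end{proof}

\begin{pro}\label{pro:rigid}
For $K=1$ there is no centered eternal solution whose temperature stays in a compact subset of $(0,\infty)$.
\end{pro}
\begin{proof}
Let $\Omega$ be the set of all values of centered eternal solutions with $\theta^{-1}\le T\le\theta$ on $\R$, and suppose that it is not empty. It is weakly compact by Proposition \ref{pro:wp}. Letting $\tau\to\infty$ in Lemma \ref{lem:dec}, we see that its elements have uniformly bounded densities. The entropy $H(g)=\int g\log g\,dv$ is finite and lower semicontinuous on $\Omega$. It attains its minimum at some $g_0\in\Omega$. Let $g_t\in\Omega$ be the corresponding solution.

Since the shear preserves volume, the $H$-theorem gives $H(g_t)+\int_0^t\mathscr D(g_s)\,ds\le H(g_0)$, where $\mathscr D\ge0$ is Boltzmann's entropy production. (For bounded solutions with all moments finite, one tests with $\log\max\{g,\delta\}$ and applies Fatou's lemma as $\delta\to0$.) By minimality, $\mathscr D(g_s)=0$ for almost every $s>0$. So $g_s$ is a centered Maxwellian for almost every $s>0$, and by continuity for all $s>0$. Then $P_{12}(g_s)=0$ and $Q(g_s,g_s)=0$. But the equation now gives $\frac d{ds}P_{12}(g_s)=-\int v_2^2\,g_s\,dv<0$, a contradiction.
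\end{proof}

\section{Collision dominated behavior at high temperature}\label{sec:hot}
\paragraph{Preparation.}
If $f$ solves \eqref{eq:main}, $\theta\ge1$ and $\eps=\theta^{-1/2}$, then
\begin{align}\label{eq:scale}
F_\tau=(f_{t+\eps\tau})^\theta\qquad\text{solves}\qquad\partial_\tau F=\eps\D F+Q(F,F).
\end{align}
We use three known results on hard spheres without shear.
\begin{enumerate}
\item[(A)] For $K=0$, the only centered eternal solution with $T=1$ is $\mu$, see \cite[Corollary 1.9]{LM}.
\item[(B)] For some $k$ one has $\norm[L^2]{\nabla Q^+(g,g)}\le C\|\jap v^kg\|_{L^2}^2$, see \cite{BD}.
\item[(C)] If $u\in L^1(\jap v^4dv)$ has zero mass, momentum and energy, then $\|e^{-\tau\Lin}u\|_4\le Ce^{-c\tau}\norm[4]u$. This is \cite[Theorem 4.2]{GMM} for data independent of $x$.
\end{enumerate}
Estimate (C) extends to measure solutions of $\partial_\tau u=-\Lin u$ with $\norm[4]{u_\tau}$ locally bounded. Indeed, such solutions are unique by \eqref{eq:Kato} with $k=2$, so they are weak limits of solutions with mollified data.

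\paragraph{Strategy.}
The term $\eps\D$ is not small in total variation, and our solutions have no derivatives. We therefore keep this term in the transport part and show by compactness that it does not destroy the contraction (C) over a fixed number of collision times. Iterating this contraction gives both the heating law and the loss of memory.

\subsection{Estimates close to the Maxwellian}
\begin{lem}\label{lem:maxw}
For every $\delta>0$ there is $T_\delta$ such that every centered solution on $[t-1,t]$ with $T(t)\ge T_\delta$ satisfies $\|f_t-\mu_{T(t)}\|_{5,T(t)}\le\delta$.
\end{lem}
\begin{proof}
Take a sequence of solutions with $\theta_n=T(f^n_t)\to\infty$, and rescale them by \eqref{eq:scale}. The functions $F^n$ have temperature one at $\tau=0$, and temperature in $[1/e,e]$ on $[-1/\eps_n,0]$. By Proposition \ref{pro:wp} (iii) and (A), $F^n\to\mu$ weakly, locally uniformly in time. It remains to prove $\norm[0]{F^n_0-\mu}\to0$, since the weight is recovered by interpolation with higher moments.

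Fix $s\le0$. By Lemma \ref{lem:dec} and interpolation, $F^n_s$ differs by $o(1)$ in $\norm[1]\cdot$ from a function that is uniformly bounded and has uniformly bounded moments. By (B), the sequence $Q^+(F^n_s,F^n_s)$ is therefore precompact for $\norm[0]\cdot$. Its weak limit is $Q^+(\mu,\mu)=\nu_\mu\mu$, so it converges to this function in norm. Also $\nu_{F^n}\to\nu_\mu$ locally uniformly, and $\eps_n\to0$.

Consequently, in \eqref{eq:Duhamel} on $[-\tau,0]$ the integral converges in $\norm[0]\cdot$ to $(1-e^{-\tau\nu_\mu})\mu$. The other term has mass at most $e^{-c_0\tau}$. Thus $\limsup_n\norm[0]{F^n_0-\mu}\le Ce^{-c\tau}$ for every $\tau$.
\end{proof}

Let $\dot\mu=\frac12(|v|^2-3)\mu$ be the derivative of $\mu_\theta$ at $\theta=1$. It satisfies $\Lin\dot\mu=0$ and $T(\dot\mu)=1$.

\begin{lem}\label{lem:step}
There are $\tau_1,\delta_1,C_1>0$ with the following property. Let $d$ solve \eqref{eq:diff} on $[0,\tau_1]$ with $K\le\delta_1$ and $\sup_\tau\norm[5]{b_\tau-\mu}\le\delta_1$. Assume that $d$ has bounded moments and zero mass and momentum. Then, with $\bar q=\sup_\tau\norm[4]{q_\tau}$,
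\begin{align}\label{eq:step}
\sup_\tau\norm[4]{d_\tau}\le C_1(\norm[4]{d_0}+\bar q),\qquad\norm[4]{d_{\tau_1}-T(d_0)\dot\mu}\le\tfrac18\norm[4]{d_0}+C_1\bar q .
\end{align}
\end{lem}
\begin{proof}
\textit{Step 1:} By Lemma \ref{lem:Q} (iii), $\norm[4]{\K_\mu\delta_v}\le\frac23|v|^5+C\jap v^4$. Outside a large ball this is at most $\frac34\nu_\mu(v)\jap v^4$. Choose $\chi\in C_c(\R^3;[0,1])$ equal to one on that ball. Replacing $b$ by $\mu$ in \eqref{eq:Kato} costs at most $C\delta_1\norm[5]d$, and $\nu_\mu\ge c\jap v$. For small $\delta_1$ we obtain
\begin{align}\label{eq:LY}
\frac d{d\tau}\norm[4]d\le-c\norm[4]d+\norm[4]{\K_\mu(\chi d)}+\norm[4]q .
\end{align}
Since $\norm[4]{\K_\mu(\chi d)}\le C\norm[4]d$, the first estimate in \eqref{eq:step} follows for any fixed $\tau_1$.

By \eqref{eq:Carleman} and Scheff\'e's lemma, $v\mapsto\K_\mu\delta_v$ is continuous with values in $L^1(\jap v^4dv)$. Hence $d\mapsto\K_\mu(\chi d)$ maps bounded, weakly convergent sequences of measures to sequences converging in $\norm[4]\cdot$.

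\textit{Step 2:} Fix $\tau_1$ and suppose that the second estimate fails for $\delta_1=1/n$ and $C_1=n$, with data $d^n,b^n,q^n,K_n$. Normalize $\norm[4]{d^n_0}+\bar q_n=1$. By Step 1, $\bar q_n\to0$, and so $\norm[4]{d^n_0}\to1$. The function $u^n=d^n-T(d^n_0)\dot\mu$ solves \eqref{eq:diff} with the source
\begin{align*}
q^n+T(d^n_0)\big(K_n\D\dot\mu+2Q(b^n-\mu,\dot\mu)\big),
\end{align*}
which tends to zero in $\norm[4]\cdot$. Along a subsequence, $u^n_\tau$ converges weakly for each $\tau$ to a solution $u$ of $\partial_\tau u=-\Lin u$. The datum $u_0$ has zero mass, momentum and energy, and $\norm[4]{u^n_0}$ is bounded by an absolute constant. By (C), $\norm[4]{u_\tau}\le Ce^{-c\tau}$. Applying \eqref{eq:LY} to $u^n$ and using Step 1, we get
\begin{align*}
\limsup_n\norm[4]{u^n_{\tau_1}}\le Ce^{-c\tau_1}+\int_0^{\tau_1}e^{-c(\tau_1-\tau)}\norm[4]{\K_\mu(\chi u_\tau)}d\tau\le C(1+\tau_1)e^{-c\tau_1},
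\end{align*}
with $c,C$ independent of $\tau_1$. If $\tau_1$ was chosen so that the right-hand side is less than $1/8$, this is a contradiction.
\end{proof}

\subsection{Growth of the temperature and loss of memory}
\begin{pro}\label{pro:heat}
Let $f$ be a centered solution on $[t-3,t]$. As $T(t)\to\infty$ we have, uniformly in $f$,
\begin{align}\label{eq:heat}
\|f_t-\mu_{T(t)}\|_{4,T(t)}=\mathcal O\big(T(t)^{-1/2}\big),\qquad\frac{T'(t)}{\sqrt{T(t)}}\to\frac{2\eta_0}3 .
\end{align}
\end{pro}
\begin{proof}
\textit{Step 1:} We prove the first estimate using only the interval $[t-2,t]$. On this interval $T^{-1/2}$ is comparable to $\eps:=T(t)^{-1/2}$. Define times going backwards by
\begin{align}\label{eq:grid}
t_0=t,\qquad t_{j+1}=t_j-\tau_1T(t_j)^{-1/2},
\end{align}
as long as they stay in $[t-1,t]$. There are at least $c/\eps$ of them. Put $D_j=\|f_{t_j}-\mu_{T(t_j)}\|_{4,T(t_j)}$. This is at most one by Lemma \ref{lem:maxw}.

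We rescale the interval $[t_{j+1},t_j]$ to $[0,\tau_1]$ by \eqref{eq:scale} with $\theta=T(t_j)$. The temperature of $F$ is $1+\mathcal O(\eps)$, so $F$ is $\delta_1$-close to $\mu$ in $\norm[5]\cdot$ by Lemma \ref{lem:maxw}. The difference $d=F-\mu$ solves \eqref{eq:diff} with $b=(F+\mu)/2$ and $q=\theta^{-1/2}\D\mu$. We have $T(d_0)=\mathcal O(\eps)$ and $\norm[4]{d_0}\le2D_{j+1}+C\eps$. Lemma \ref{lem:step} gives $D_j\le\frac14D_{j+1}+C\eps$. Therefore $D_0\le4^{-c/\eps}+C\eps\le C\eps$.

\textit{Step 2:} Take a sequence of solutions with $\eps_n\to0$ and rescale by \eqref{eq:scale} at time $t$. By Step 1, $|P_{12}(F^n_\tau)|\le C\eps_n$ for $\tau\in[-1/\eps_n,0]$. Hence $|T(F^n_\tau)-1|\le C\eps_n^2|\tau|$. It follows that $u^n=(F^n-\mu)/\eps_n$ is bounded in $\norm[4]\cdot$ on this interval, and that $T(u^n_\tau)\to0$ for each $\tau$. It solves
\begin{align*}
\partial_\tau u^n=-\Lin u^n-v_1v_2\,\mu+\eps_n\big(\D u^n+Q(u^n,u^n)\big).
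\end{align*}
Any weak limit $u$ is a bounded solution of $\partial_\tau u=-\Lin u-v_1v_2\mu$ on $(-\infty,0]$ with zero mass, momentum and energy. By (C) it equals $-\Lin^{-1}[v_1v_2\mu]$. Thus $P_{12}(u^n_0)\to-\eta_0$. In the original variables $T'/\sqrt T=-\frac23P_{12}(u^n_0)$, which gives the claim.
\end{proof}

We fix $T_0\ge1$ such that, under the assumptions of Proposition \ref{pro:heat},
\begin{align}\label{eq:T0}
T(t)\ge T_0\quad\Longrightarrow\quad T'(t)\ge\tfrac13\eta_0\sqrt{T(t)} .
\end{align}
The next proof is a cone argument of the kind used for exponential tracking of inertial manifolds \cite{FST}.

\begin{pro}\label{pro:memory}
There are $T_1,c,C>0$ with the following property. Let $f,\bar f$ be centered solutions on $[t_*-2,t^*]$ with $T_f\ge T_1$ on $[t_*,t^*]$ and $T_f(t^*)=T_{\bar f}(t^*)$. Then for all $t\in[t_*,t^*]$
\begin{align*}
\frac12\le\frac{T_{\bar f}(t)}{T_f(t)}\le2,\qquad\norm[4,T_f(t)]{f_t-\bar f_t}\le C\exp\Big(-c\int_{t_*}^t\sqrt{T_f(s)}\,ds\Big).
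\end{align*}
\end{pro}
\begin{proof}
Here $o(1)$ denotes quantities that tend to zero as $T_1\to\infty$, uniformly in all other data. Define the times $t_j$ by \eqref{eq:grid} for $f$, starting from $t_0=t^*$ and stopping at the first $t_N\le t_*$. Put
\begin{align*}
D_j=\norm[4,T_f(t_j)]{f_{t_j}-\bar f_{t_j}},\qquad\alpha_j=\norm[4]{\dot\mu}\,\Big|1-\frac{T_{\bar f}(t_j)}{T_f(t_j)}\Big| .
\end{align*}
Fix $\beta>0$ so small that $\norm[4]{\dot\mu}|1-\theta|\le\beta$ implies $|1-\theta|\le\frac12$ and $\norm[4]{\mu_\theta-\mu}\le2\norm[4]{\dot\mu}|1-\theta|$. We show by induction on $j$ that
\begin{align}\label{eq:cone}
\alpha_j\le\beta,\qquad\alpha_j\le D_j/4 .
\end{align}
This holds for $j=0$, since $\alpha_0=0$. Assume it for some $j<N$. Lemma \ref{lem:maxw} gives $D_j\le o(1)+2\alpha_j$, so that $\alpha_j=o(1)$ by \eqref{eq:cone}. Since $|T'|\le T$, both temperatures equal $(1+o(1))T_f(t_j)$ on $[t_{j+1},t_j]$. In particular $\alpha_{j+1}\le\beta$.

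Rescale this interval with $\theta=T_f(t_j)$. Both rescaled solutions are $o(1)$-close to $\mu$ in $\norm[5]\cdot$, so Lemma \ref{lem:step} applies to their difference $d$, with $q=0$. Using also $\frac d{d\tau}T(d)=-\frac23\theta^{-1/2}P_{12}(d)$, we find
\begin{align}\label{eq:rec}
D_j\le(1+o(1))\big(\tfrac18D_{j+1}+\alpha_{j+1}\big),\qquad|\alpha_j-\alpha_{j+1}|\le o(1)\,D_{j+1} .
\end{align}
If $\alpha_{j+1}>D_{j+1}/4$, then \eqref{eq:rec} gives $D_j\le2\alpha_{j+1}$ and $\alpha_j>\alpha_{j+1}/2\ge D_j/4$. This contradicts \eqref{eq:cone}. Hence \eqref{eq:cone} holds for $j+1$.

Now \eqref{eq:cone} and \eqref{eq:rec} imply $D_j\le D_{j+1}/2$ for all $j<N$, and $D_N\le C$ by Lemma \ref{lem:maxw}. For $t\in[t_{j+1},t_j]$, the first estimate in \eqref{eq:step} bounds the distance by $C2^{-(N-j)}$. Since $\int_{t_*}^t\sqrt{T_f}\,ds\le2\tau_1(N-j)$, the proof is complete.
\end{proof}

\section{Shear dominated behavior at low temperature}\label{sec:cold}
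\paragraph{Strategy.}
We first count the particles with $|v_2|\ge r$, a set that is invariant under the shear. Their number grows exponentially as long as the gas is cold. Read backwards in time, this forces an eternal solution to have an atom of almost full mass. Only then can the equation be linearized in total variation, and we conclude with the Perron--Frobenius theory for \eqref{eq:lin0}.

\subsection{Instability of the Dirac mass}
For a centered solution and $r>0$ put
\begin{align*}
y_r(t)=f_t(\{|v_2|\ge r\}),\qquad Z_r(t)=\int(|v|-r)_+\,f_t(dv).
\end{align*}

\begin{lem}\label{lem:y}
We have $y_r'\ge-2ry_r+\frac12(1-y_r)Z_{4r}$. In particular $e^{2rt}y_r(t)$ is nondecreasing, and for $s\le t$
\begin{align}\label{eq:y}
y_r(t)\ge e^{-2r(t-s)}\min\Big\{\frac12,\ y_r(s)+\frac14\int_s^tZ_{4r}(s')\,ds'\Big\}.
\end{align}
\end{lem}
\begin{proof}
Let $E=\{|v_2|\ge r\}$. By \eqref{eq:Duhamel}, $y_r'=Q^+(f,f)(E)-\int_E\nu_f\,f(dv)$. Lemma \ref{lem:Q} (i) gives
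\begin{align*}
Q^+(\delta_v,\delta_{v_*})(E)\ge(|v-v_*|-2r)_+ .
\end{align*}
The pairs with $v_*\in E$ thus compensate the loss term up to $2ry_r$. Therefore
\begin{align*}
y_r'\ge-2ry_r+I,\qquad I=\iint_{\R^3\times E^c}(|v-v_*|-2r)_+\,f(dv)f(dv_*).
\end{align*}
Next, integrate the inequality
\begin{align*}
(|v-w|-4r)_+\le(|v-v_*|-2r)_++(|w-v_*|-2r)_+
\end{align*}
against $f$ over $v,w\in\R^3$ and $v_*\in E^c$. Jensen's inequality in $w$ then yields $(1-y_r)Z_{4r}\le2I$, which proves the differential inequality. For \eqref{eq:y}, integrate it if $y_r\le\frac12$ on $[s,t]$, and otherwise use the monotonicity of $e^{2rt}y_r$.
\end{proof}

Fix $r_0=10^{-7}$ and $T_c=r_0^2/48$. Then $T\le T_c$ implies $M_1\le r_0/4$.

\begin{lem}\label{lem:ignition}
There is $\kappa>0$ such that every centered solution with $T\le T_c$ on $[t,t+400]$ satisfies
\begin{align}\label{eq:ignition}
y_{r_0}(t+400)\ge e^{400\kappa}\,y_{r_0}(t),\qquad y_{2r}(t+400)\ge r\,y_r(t)\quad\text{for }0<r\le r_0 .
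\end{align}
\end{lem}
\begin{proof}
Let $r\le r_0$, $s\in[t,t+200]$ and $p(s)=f_s(\{|v|\ge100r\})$. Consider a velocity with $|v_2|\ge r$ and $|v|<100r$. It satisfies $|\Sigma_{200}v|\ge100r$. Along its characteristic we have $\nu_f\le201\cdot100r+M_1$, so the integral of $\nu_f$ over $[s,s+200]$ is less than $\log2$. The first term in \eqref{eq:Duhamel} therefore gives $p(s+200)\ge\frac12(y_r(s)-p(s))$.

Since $y_r(s)\ge\frac12y_r(t)$, we obtain $p(s)+p(s+200)\ge\frac14y_r(t)$. Integrating in $s$ and using $Z_{4r}\ge Z_{8r}\ge92r\,p$, we find
\begin{align*}
\frac14\int_t^{t+400}Z_{4r}\,ds\ge\frac14\int_t^{t+400}Z_{8r}\,ds\ge\frac{92r}4\cdot50\,y_r(t)\ge1000\,r\,y_r(t).
\end{align*}
By Markov's inequality $y_{r_0}\le\frac14$. Hence \eqref{eq:y} yields
\begin{align*}
y_{r_0}(t+400)\ge e^{-800r_0}(1+1000r_0)\,y_{r_0}(t),\qquad y_{2r}(t+400)\ge e^{-1600r}\,1000\,r\,y_r(t).
\end{align*}
The first factor is larger than one and the second is larger than $r$.
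\end{proof}

\begin{lem}\label{lem:escape}
No centered solution other than $\delta_0$ satisfies $T\le T_c$ for all large times. Moreover, there is a centered eternal solution with $T(0)=T_c$ and $T\le T_c$ on $(-\infty,0]$.
\end{lem}
\begin{proof}
Suppose that $f\neq\delta_0$ and $T\le T_c$ on $[t_0,\infty)$. By \eqref{eq:y}, $y_r(t_0+1)>0$ for some $r=2^{-j}r_0$. The second inequality in \eqref{eq:ignition} makes $y_{r_0}$ positive at a later time, and the first one then makes it unbounded. This is impossible.

Now start from the Maxwellians $\mu_{1/n}$ and let $t_n$ be the first time at which $T=T_c$. It is finite by the first part, and $t_n\to\infty$ because $T'\le T$. Translate by $t_n$ and apply Proposition \ref{pro:wp} (iii).
\end{proof}

\subsection{Structure of cold eternal solutions}
We call a centered eternal solution \emph{cold} if $T(t)\le T_c$ for all sufficiently negative $t$. Its moments are then bounded as $t\to-\infty$. In the rest of this section, $\mathcal O$ refers to the limit $t\to-\infty$.

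\begin{pro}\label{pro:atom}
Every cold solution has the form $f_t=m_t\delta_0+h_t(v)\,dv$ with $m_t=\exp(-\int_{-\infty}^tM_1\,ds)$. Moreover, $\norm[4]{h_t}=\mathcal O(e^{at})$ for some $a>0$.
\end{pro}
\begin{proof}
\textit{Step 1: Decay on small scales.} By \eqref{eq:ignition}, $y_{r_0}(t)=\mathcal O(e^{\kappa t})$. For very negative $t$, let $j$ be the smallest integer such that $r=2^{-j}r_0$ satisfies $4r\le(1+|t|)^{-2}$. Then $j=\mathcal O(\log|t|)$. Applying the second inequality in \eqref{eq:ignition} $j$ times gives
\begin{align*}
y_r(t)\le r^{-j}\,y_{r_0}(t+400j)\le\exp\big(C\log^2|t|+\kappa t\big)=\mathcal O(e^{\kappa t/2}).
\end{align*}
Inequality \eqref{eq:y} on $[t-1,t]$ then shows that $\int_{t-1}^tZ_{4r}\,ds=\mathcal O(e^{\kappa t/2})$. On this interval $4r\le s^{-2}$. Summing over unit intervals, we obtain
\begin{align}\label{eq:Z}
\int_{-\infty}^tZ_{s^{-2}}(s)\,ds=\mathcal O(e^{\kappa t/2}).
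\end{align}
Let $h_s$ be the restriction of $f_s$ to $\R^3\setminus\{0\}$. Then
\begin{align}\label{eq:M1}
M_1(s)\le s^{-2}\norm[0]{h_s}+Z_{s^{-2}}(s).
\end{align}
In particular $M_1$ is integrable at $-\infty$.

\textit{Step 2: The atom.} Let $f_{s,t}$ be the image of $f_s$ under $\Sigma_{t-s}$. Since $\norm[0]{Q(f,f)}\le4M_1$, we have $\norm[0]{f_t-f_{s,t}}\le4\int_s^tM_1$. The first moment of $f_{s,t}$ is at most $(1+t-s)M_1(s)$. As $M_1$ is integrable, this tends to zero along a sequence $s\to-\infty$, and so $f_{s,t}\to\delta_0$ weakly along it. By lower semicontinuity,
\begin{align*}
2\norm[0]{h_t}=\norm[0]{f_t-\delta_0}\le4\int_{-\infty}^tM_1\,ds .
\end{align*}
Inserting \eqref{eq:M1} and \eqref{eq:Z}, we arrive at
\begin{align*}
\sup_{s\le t}\norm[0]{h_s}\le\frac2{|t|}\sup_{s\le t}\norm[0]{h_s}+\mathcal O(e^{\kappa t/2}).
\end{align*}
Thus $\norm[0]{h_t}=\mathcal O(e^{\kappa t/2})$, and $\norm[4]{h_t}\le\norm[0]{h_t}^{1/2}\norm[8]{f_t}^{1/2}=\mathcal O(e^{\kappa t/4})$. The gain term has no atoms, so $m_t=f_t(\{0\})$ solves $m'=-M_1m$ with $m_{-\infty}=1$.

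\textit{Step 3: Absolute continuity.} Restrict \eqref{eq:Duhamel} to $v\ne0$ and let $s\to-\infty$. This gives
\begin{align*}
h_t=\int_{-\infty}^t\Tr^f_{s,t}\,Q^+(2m_s\delta_0+h_s,h_s)\,ds .
\end{align*}
By Lemma \ref{lem:Q} (i), $\Ra(h_t)\le2\int_{-\infty}^t(1+t-s)\norm[0]{h_s}ds<\infty$ for every $t$. By Lemma \ref{lem:Q} (ii), the integrand above has a density, and hence so has $h_t$.
\end{proof}

Since $m=1-\int h\,dv$, the function $h$ solves the closed equation
\begin{align}\label{eq:h}
\partial_th=\D h-|v|h+Jh+\N(h),\qquad\N(h)=Q(h,h)-\Big(\int h\,dv\Big)(Jh-|v|h).
\end{align}
The nonlinearity satisfies $\|\N(h)-\N(\bar h)\|_4\le C(\norm[5]h+\|\bar h\|_5)\|h-\bar h\|_5$. All moments of cold solutions are bounded near $-\infty$, so the loss of weight can be handled by H\"older's inequality. For two cold solutions and every $\vartheta\in(0,1)$ we get, for $t\le0$,
\begin{align}\label{eq:N}
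\norm[4]{\N(h_t)}\le C\norm[4]{h_t}^{3/2},\qquad\|\N(h_t)-\N(\bar h_t)\|_4\le C_\vartheta\big(\norm[4]{h_t}+\|\bar h_t\|_4\big)^{3/4}\|h_t-\bar h_t\|_4^{1-\vartheta}.
\end{align}
We also note a consequence of \eqref{eq:stab}, obtained by letting $s\to-\infty$:
\begin{align}\label{eq:super}
\|h_t-\bar h_t\|_4=\mathcal O(e^{bt})\ \text{ for every }b>0\quad\Longrightarrow\quad f=\bar f .
\end{align}

\subsection{The linearized equation}
Let $\Lambda(v)=2+|v|^4$ and $X=L^1(\Lambda\,dv)$, with norm $\norm\cdot$ equivalent to $\norm[4]\cdot$. We use the following Perron--Frobenius theorem, see \cite[Section VI.3]{EN2} and \cite{Webb}.
\begin{enumerate}
\item[(D)] Let $S_t$ be a positive, irreducible $C_0$-semigroup on $X$ whose essential growth bound is smaller than its growth bound $\lambda$. Then there are $\Phi\in X$ and $\psi\in X^*$, both positive almost everywhere, and $\lambda'<\lambda$ such that $\jap{\Phi,\psi}=1$, $S_t\Phi=e^{\lambda t}\Phi$, $S_t^*\psi=e^{\lambda t}\psi$ and
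\begin{align}\label{eq:gap}
\|S_th-e^{\lambda t}\jap{h,\psi}\Phi\|\le Ce^{\lambda't}\norm h .
\end{align}
\end{enumerate}

\begin{pro}\label{pro:lin}
Equation \eqref{eq:lin0} defines a positive $C_0$-semigroup $S_t$ on $X$ to which (D) applies, with $\lambda>0$. Moreover, for every $a>0$ there are $\ell,C>0$ such that
\begin{align}\label{eq:Harnack}
\norm{S_\ell h}\le e^{a\ell/2}\norm h+C\jap{h,\psi}\qquad\text{for all }0\le h\in X .
\end{align}
\end{pro}
\begin{proof}
\textit{Step 1: Construction.} Let $V_t$ be the semigroup generated by $\D-|v|$. By Lemma \ref{lem:Q} (iii) and a direct computation,
\begin{align}\label{eq:Lambda}
J^*\Lambda=4|v|+\tfrac23|v|^5,\qquad|\D^*\Lambda|\le2|v|^4,\qquad\D^*\Lambda-|v|\Lambda\le0 .
\end{align}
Thus $\norm{V_t}\le1$. Also $J^*\Lambda\le\frac34\big((4+|v|)\Lambda-\D^*\Lambda\big)$, and therefore
\begin{align*}
\int_0^\infty e^{-4t}\norm{JV_th}dt\le\tfrac34\norm h .
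\end{align*}
The Dyson--Phillips series then converges to a positive $C_0$-semigroup with $S_t=V_t+\int_0^tV_{t-s}JS_s\,ds$. This is the Miyadera--Voigt theorem \cite[Section III.3]{EN1}. The same bound gives uniqueness for Duhamel's equation among functions with $\norm[5]{h_t}$ locally integrable. In particular, cold solutions satisfy
\begin{align}\label{eq:hDuh}
h_t=S_{t-s}h_s+\int_s^tS_{t-r}\N(h_r)\,dr .
\end{align}

\textit{Step 2: Essential growth bound.} Let $\rho\in(0,1]$ and $\chi=\ind_{\{\rho\le|v|\le7\}}$. Let $B_t$ be the semigroup constructed as in Step 1 with $J(1-\chi)$ in place of $J$. By \eqref{eq:Lambda},
\begin{align*}
\D^*\Lambda-|v|\Lambda+(1-\chi)J^*\Lambda\le2\rho\Lambda .
\end{align*}
Indeed, $J^*\Lambda\le2\rho\Lambda$ for $|v|<\rho$, and $2|v|^4+2|v|-\frac13|v|^5\le0$ for $|v|>7$. Hence $\norm{B_t}\le e^{2\rho t}$. The operator $J\chi$ has norm at most $14$, and $S_t=S^0_t+S^1_t$ with the positive operators
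\begin{align*}
S^0_t=B_t+\int_0^tB_{t-s}J\chi V_s\,ds,\qquad S^1_t=\int_0^tB_{t-s}J\chi(S_s-V_s)\,ds .
\end{align*}
For $h\ge0$ and $s\le t$, Lemma \ref{lem:Q} (i) gives $\Ra((S_s-V_s)h)\le C_t\norm h$. If $v_*=0$, then $|v'|\le|v|$. So \eqref{eq:Carleman} yields $J\chi(S_s-V_s)h\le C_t\norm h\,|v|^{-1}\ind_{\{|v|\le7\}}$. Consequently there is $g_t\in X$ such that
\begin{align}\label{eq:split}
\norm{S^0_t}\le(1+14t)e^{2\rho t},\qquad0\le S^1_th\le\norm h\,g_t\quad\text{for }h\ge0 .
\end{align}
Thus $S^1_t$ is weakly compact. On an $L^1$ space the product of two weakly compact operators is compact, so adding $S^1_t$ does not change the essential spectral radius. Since $\rho$ is arbitrary, the essential growth bound of $S_t$ is at most zero.

\textit{Step 3: The growth bound $\lambda$ is positive.} Suppose that $\lambda\le0$, and take the cold solution $f\ne\delta_0$ of Lemma \ref{lem:escape}. If $\norm{h_t}=\mathcal O(e^{at})$ with $a>0$, we may let $s\to-\infty$ in \eqref{eq:hDuh}. With \eqref{eq:N} this gives $\norm{h_t}=\mathcal O(e^{3at/2})$. Starting from Proposition \ref{pro:atom} and iterating, we obtain $f=\delta_0$ from \eqref{eq:super}, a contradiction.

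\textit{Step 4: Irreducibility.} Let $\Omega$ be a set of positive measure such that the functions vanishing outside $\Omega$ form an invariant subspace. We have to show that $\Omega$ has full measure. For $h\ge0$ with compact support,
\begin{align*}
V_th\le S_th,\qquad\frac1t\int_0^tV_{t-s}JV_sh\,ds\le\frac1tS_th,
\end{align*}
and the left-hand side of the second inequality tends to $Jh$ as $t\to0$. So if $h$ vanishes outside $\Omega$, the same holds for $V_th$, $Jh$ and $J^2h$. By Lemma \ref{lem:Q} (i) and (ii), $J^2$ has the kernel
\begin{align*}
(J^2\delta_v)(w)=\frac4{\pi|w|}\,\ind_{C_v}(w),\qquad C_v=\Big\{w\neq0:\ 2|w|<|v|+v\cdot\frac w{|w|}\Big\}.
\end{align*}
Hence $\Omega$ contains $C_v$, up to a null set, for every $v$ in the essential support of $\Omega$. This support contains a point $v$ with $v_2\ne0$, and therefore also $\Sigma_tv$ for all $t\ge0$. As $t\to\infty$, $|\Sigma_tv|\to\infty$ and the direction of $\Sigma_tv$ converges. So the open sets $C_{\Sigma_tv}$ cover $\R^3$ except for a half-line. Now (D) applies.

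\textit{Step 5: Proof of \eqref{eq:Harnack}.} Take $\rho=\min\{a/8,1\}$ and $\ell$ so large that $\norm{S^0_\ell}+1\le e^{a\ell/2}$. Since $\psi>0$ almost everywhere, there is $\xi>0$ with $\int_{\{\psi<\xi\Lambda\}}g_\ell\Lambda\,dv\le1$. By \eqref{eq:split},
\begin{align*}
\norm{S^1_\ell h}\le\norm h+\xi^{-1}\jap{S_\ell h,\psi}=\norm h+\xi^{-1}e^{\lambda\ell}\jap{h,\psi}.
\end{align*}
Adding the bound for $S^0_\ell h$ completes the proof.
\end{proof}

We normalize $\int\Phi\,dv=1$.

\subsection{Uniqueness of cold eternal solutions}
\begin{pro}\label{pro:cold}
For every cold solution there is $A\ge0$ such that $\|h_t-Ae^{\lambda t}\Phi\|=\mathcal O(e^{3\lambda t/2})$. Two cold solutions with the same $A$ coincide.
\end{pro}
\begin{proof}
\textit{Step 1: The decay rate is $\lambda$.} Suppose that $\norm{h_t}=\mathcal O(e^{at})$ with $0<a<\lambda$ and $3a/2\ne\lambda$. Put $a'=\min\{3a/2,\lambda\}$. By \eqref{eq:hDuh} and \eqref{eq:N},
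\begin{align}\label{eq:psi}
\frac d{dt}\Big(e^{-\lambda t}\jap{h_t,\psi}\Big)=e^{-\lambda t}\jap{\N(h_t),\psi}=\mathcal O\big(e^{(3a/2-\lambda)t}\big).
\end{align}
Integration from $t$ to $0$ gives $\jap{h_t,\psi}=\mathcal O(e^{a't})$. Since $h\ge0$, estimate \eqref{eq:Harnack} and formula \eqref{eq:hDuh} yield
\begin{align*}
\norm{h_t}\le e^{a\ell/2}\norm{h_{t-\ell}}+Ce^{a't}.
\end{align*}
We iterate this backwards in time. The remainder $e^{aj\ell/2}\norm{h_{t-j\ell}}$ tends to zero, and the resulting series converges because $a'>a/2$. Thus $\norm{h_t}=\mathcal O(e^{a't})$. Starting from Proposition \ref{pro:atom}, with $a$ slightly decreased if necessary, finitely many repetitions give $\norm{h_t}=\mathcal O(e^{\lambda t})$.

\textit{Step 2: The leading term.} Now $\norm{\N(h_t)}=\mathcal O(e^{3\lambda t/2})$. By the identity in \eqref{eq:psi}, $e^{-\lambda t}\jap{h_t,\psi}$ has a limit $A\ge0$ at $-\infty$. By \eqref{eq:gap}, $S_{t-s}h_s\to Ae^{\lambda t}\Phi$ as $s\to-\infty$. Therefore
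\begin{align}\label{eq:fixed}
h_t=Ae^{\lambda t}\Phi+\int_{-\infty}^tS_{t-s}\N(h_s)\,ds .
\end{align}
The integral is $\mathcal O(e^{3\lambda t/2})$, because $\norm{S_t}\le Ce^{\lambda t}$.

\textit{Step 3: Uniqueness.} Let $h,\bar h$ have the same $A$. By Step 2, $\|h_t-\bar h_t\|=\mathcal O(e^{bt})$ with $b=3\lambda/2$. Suppose that this holds for some $b>\lambda$. Estimate \eqref{eq:N} with $\vartheta=\lambda/(4b)$ gives $\|\N(h_t)-\N(\bar h_t)\|=\mathcal O(e^{(b+\lambda/2)t})$. By \eqref{eq:fixed}, the bound on $h-\bar h$ then holds with $b+\lambda/2$ in place of $b$. So it holds for every $b$, and \eqref{eq:super} concludes the proof.
\end{proof}

\section{Conclusion of the proofs}\label{sec:end}
The two regimes are joined by the following proposition. Its first step is a standard argument from the theory of uniform persistence, see \cite{HW}.

\begin{pro}\label{pro:global}
\begin{enumerate}
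\item[(i)] Every centered solution $f\neq\delta_0$ satisfies $\sqrt{T(t)}/t\to\eta_0/3$ as $t\to\infty$.
\item[(ii)] Every centered eternal solution satisfies $T(t)\to0$ as $t\to-\infty$.
\end{enumerate}
\end{pro}
\begin{proof}
\textit{(i)} By Lemma \ref{lem:escape}, each maximal interval on which $T<T_c$ is bounded above. We claim that the lengths of these intervals are bounded for large times. Otherwise we translate the left endpoints of longer and longer intervals to the origin. Proposition \ref{pro:wp} (iii) then produces a solution with $T(0)=T_c$ and $T\le T_c$ on $[0,\infty)$, contrary to Lemma \ref{lem:escape}.

Since $|T'|\le T$, it follows that $\liminf_{t\to\infty}T(t)>0$. If $T$ were bounded for large times, a limit of the translates $f_{n+t}$ would contradict Proposition \ref{pro:rigid}. So $T$ exceeds $T_0$ at arbitrarily large times. By \eqref{eq:T0} it tends to infinity, and \eqref{eq:heat} gives $(\sqrt T)'\to\eta_0/3$.

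\textit{(ii)} By \eqref{eq:T0}, $T(s)\le\max\{T_0,T(0)\}$ for all $s\le0$. Suppose that $T(t_n)\ge c>0$ along a sequence $t_n\to-\infty$. Then a limit of the translates $f_{t_n+t}$ is an eternal solution, different from $\delta_0$, whose temperature is bounded on $\R$. This contradicts (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique} and Theorem \ref{thm:structure}]
By Proposition \ref{pro:global} (ii), every centered eternal solution is cold. By Proposition \ref{pro:cold}, it is determined by the number $A\ge0$, and $A=0$ corresponds to $\delta_0$. Translating time by $s$ multiplies $A$ by $e^{\lambda s}$. Lemma \ref{lem:escape} provides a solution with $A>0$. Let $G$ be its translate with $A=1$. This proves Theorem \ref{thm:unique}.

Part (i) of Theorem \ref{thm:structure} is Proposition \ref{pro:atom}, and the first estimate in (ii) is Proposition \ref{pro:cold}. It shows that $e^{-\lambda t}T_G(t)\to T(\Phi)>0$ and $e^{-\lambda t}P_{12}(G_t)\to P_{12}(\Phi)$ as $t\to-\infty$. Integrating $T'=-\frac23P_{12}$ from $-\infty$ gives $\lambda T(\Phi)=-\frac23P_{12}(\Phi)$, which completes (ii). Part (iii) follows from Proposition \ref{pro:global} (i) and Proposition \ref{pro:heat}.
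\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:attract}]
Note that $T_G$ takes every value in $(0,\infty)$. By \eqref{eq:T0}, it takes each value above $T_0$ exactly once.

\textit{(i)} Let $f^n$ be any solutions, let $t_n\to\infty$ and put $\theta_n=T(f^n_{t_n})$. It suffices to show that $\inf_sW_2(f^n_{t_n},G_s)\to0$ along a subsequence.

If $\theta_n$ is bounded, a subsequence of $f^n_{t_n+t}$ converges, with all moments, to a centered eternal solution. By Theorem \ref{thm:unique} its value at $t=0$ is either some $G_s$ or $\delta_0$, and $\delta_0$ is the $W_2$-limit of $G_s$ as $s\to-\infty$.

If $\theta_n\to\infty$, choose $s_n$ with $T_G(s_n)=\theta_n$. Proposition \ref{pro:memory} with $t_*=t_n-1$ and $t^*=t_n$ gives
\begin{align*}
W_2(f^n_{t_n},G_{s_n})^2\le2\int|v|^2\,|f^n_{t_n}-G_{s_n}|(dv)\le C\theta_n\,e^{-c\sqrt{\theta_n}}\to0 .
\end{align*}

\textit{(ii)} Let $s_0$ be the unique time with $T_G(s_0)=2T_0$. Let $t_n'$ be the first time at which $f^n$ has temperature $2T_0$. It is finite by Proposition \ref{pro:global} (i), and $t_n'\to\infty$ since $T'\le T$. Every limit point of $f^n_{t_n'+t}$ is a centered eternal solution with temperature $2T_0$ at $t=0$. By Theorem \ref{thm:unique} it equals $G_{s_0+t}$. So the whole sequence converges, and we take $t_n=t_n'-s_0$.

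\textit{(iii)} By Proposition \ref{pro:global} (i), there is $t_*\ge2$ with $T_f\ge T_1$ on $[t_*,\infty)$. For each integer $n>t_*$ choose $s_n$ with $T_G(n+s_n)=T_f(n)$. Apply Proposition \ref{pro:memory} with $\bar f_t=G_{t+s_n}$ and $t^*=n$. Its first estimate shows that $T_G(t_*+s_n)$ stays in a compact subset of $(0,\infty)$. Hence $s_n$ is bounded, and a subsequence converges to some $s$. By lower semicontinuity of the norm, the second estimate gives
\begin{align*}
\norm[4,T_f(t)]{f_t-G_{t+s}}\le C\exp\Big(-c\int_{t_*}^t\sqrt{T_f(r)}\,dr\Big)\qquad\text{for all }t\ge t_* .
\end{align*}
For large $t$ the integral is at least $\eta_0t^2/12$, and $\norm[4]\cdot\le T_f(t)^2\norm[4,T_f(t)]\cdot$. This proves the asserted rate. Finally, $s$ is unique because $T_G'(t)\to\infty$ as $t\to\infty$, so that the temperatures of two different translates of $G$ drift apart.
\end{proof}

\end{document}
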